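\documentclass[12pt,a4paper]{amsart}

\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{mathtools}
\usepackage{microtype}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\GL}{\mathbf{GL}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\Pow}{\mathcal P}
\newcommand{\calT}{\mathcal T}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbB}{\mathbb B}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\otp}{\operatorname{otp}}
\newcommand{\dom}{\operatorname{dom}}
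\newcommand{\acc}{\operatorname{acc}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\Inst}{\operatorname{Inst}}
\newcommand{\rest}{{\upharpoonright}}
\newcommand{\bv}[1]{\lVert #1\rVert}

\title[The monadic theory of $\omega_n$]{The Club Topology and the Decidability of the Monadic Theory of $\omega_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the interval and club topologies on the ordinals when quantification over sets is allowed, that is, the monadic second-order theory of ordinals. For every $n<\omega$ we construct a cofinality preserving generic extension of $L$ in which the monadic theory of $\omega_n$, and that of the class of all ordinals below $\omega_{n+1}$, is decidable. No large cardinals are used. The consistency of decidability was known for $\omega_2$, relative to a weakly compact cardinal. We also prove the consistency of a splitting principle for stationary subsets of $\omega_2$, which Shelah left open in 1975.
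\end{abstract}
\maketitle

\section{Introduction}

Let $\tau_0$ be the interval topology on the ordinals, and let $\tau_{m+1}$ be obtained from $\tau_m$ by declaring all derived sets open \cite{Bagaria}. Write $d_m$ for the derivative operator of $\tau_m$. Thus $d_0(A)$ consists of the limit points of $A$, and $d_1(A)$ consists of the ordinals in which $A$ is stationary. Each $d_m$ interprets the diamond of the provability logic $\GL$. Blass \cite{Blass} proved that $\GL$ is complete for the club topology $\tau_1$ under square principles, and Beklemishev \cite{Bek} treated $\tau_0$ and $\tau_1$ together. Starting from large cardinals, Golshani \cite{Golshani} recently obtained a model in which $\GL$ is complete for every $\tau_m$.

These results determine the identities of the algebras $(\Pow(\Omega),d_m)$. Here we ask for their full first-order theory. Already for $d_0$ and $d_1$ this is a classical problem, the decision problem for the monadic second-order theory of ordinals. All the $d_m$ are monadically definable. Conversely, Shelah \cite{Sh75} showed that the monadic theory of $\omega_2$ is recursive in the first-order theory of $\Pow(\omega_2)/\NS$ with the operator $d_1$.

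B\"uchi \cite{BS} proved that the monadic theory of the ordinals below $\omega_2$ is decidable. From $\omega_2$ on, the theory depends on the model of set theory. In the introduction to \cite{Sh75}, Shelah conjectured that under $V=L$ the monadic theory of $\omega_2$, and even of each $\omega_n$, is decidable. He isolated a splitting principle $(**)$ for this purpose, and reported that Magidor had refuted it in $L$, while its consistency remained open. Gurevich, Magidor and Shelah \cite{GMS} showed, relative to a weakly compact cardinal, that the monadic theory of $\omega_2$ can have any Turing degree, and in particular can be decidable. Lifsches and Shelah \cite{LS} showed that no large cardinal is needed to make it complicated. Shelah later asked whether the monadic theory of all well-orders can be decidable \cite[Problem 2.7]{Sh00}. To our knowledge, no model was known in which the theory of $\omega_3$ is decidable, and none for $\omega_2$ without large cardinals.

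Our main theorem gives such models for every $\omega_n$.

\begin{theorem}\label{thm:main}
Let $1\leq n<\omega$. Assume GCH and $\square_{\omega_j}$ for $1\leq j<n$. Then there is a cofinality preserving generic extension in which the monadic theory of the class of ordinals below $\omega_{n+1}$ is decidable. In this extension the monadic theory of $\omega_k$ is decidable for every $k\leq n$.
\end{theorem}

The hypotheses hold in $L$ by Jensen \cite{Jensen}. So for each $n$ the conclusion of Shelah's conjecture is consistent relative to ZFC alone. The model depends on $n$, although the algorithm is uniform in $n$. We make no claim about $L$ itself, and we do not settle the problem for the class of all well-orders. In the last section we prove that $(**)$ is consistent.

The proof attaches to each finite coloring of $\omega_j$ a finite invariant, its \emph{pattern}, and shows that every formally possible refinement of the pattern comes from a refinement of the coloring. Blass and Golshani realize finite trees by disjoint sets of ordinals. We have to do this inside an arbitrary coloring given in advance. For that purpose we force, one cofinality at a time and from the top down, that colorings of ordinals can be uniformized on clubs. It is a theorem of ZFC that some colorings cannot be uniformized (Remark~\ref{rem:zfc}). In our model the obstruction is local, and the pattern records it.

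Several ingredients have precedents. Uniformization at $\omega_2$ was forced by Steinhorn and King \cite{SK}, and was applied to monadic logic in \cite{LS}. Our iterations resemble those for generalized Martin's axiom \cite{Sh78}, but they lack the closure used there. The use of generic colorings as obstructions to separation goes back to Tall \cite{Tall}. The lifting of patterns is an analogue of the bisimulation quantifiers for $\GL$ \cite{Visser}. The final decision procedure is Shelah's composition method \cite{Sh75}, in the algebraic form used for countable orders in \cite{CCP}.

\section{Preliminaries}\label{sec:prelim}

\subsection{The club topology}

Fix $n\geq1$ and put $\kappa=\omega_n$. For $j\leq n$ let
\[
 E_j=\{\alpha\leq\kappa:\cf\alpha=\omega_j\},\qquad X_j=\bigcup_{k<j}E_k .
\]
Thus $E_n=\{\kappa\}$ and $X_0=\emptyset$. For a set $D$ of ordinals, $\acc D$ is the set of limit points of $D$ below $\sup D$. We count $0$ as a nonlimit ordinal. We speak of stationarity in $\delta$ only when $\cf\delta>\omega$, and ``almost all $\gamma<\delta$'' refers to the club filter of $\delta$. Note that $X_j$ contains a club of every $\delta\leq\kappa$ with $\omega<\cf\delta\leq\omega_j$.

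A set $Y\subseteq X_j$ is \emph{$j$-clopen} if it is clopen in the subspace $X_j$ of the club topology. Explicitly, for every $\gamma\in X_j\setminus E_0$, the set $Y$ contains a club of $\gamma$ if $\gamma\in Y$, and is nonstationary in $\gamma$ otherwise. The $j$-clopen sets form a Boolean algebra of subsets of $X_j$.

\subsection{Square sequences}

Recall that $\square_{\omega_j}$ provides clubs $c_\rho\subseteq\rho$ of order type at most $\omega_j$, for limit $\rho<\omega_{j+1}$, such that $c_\sigma=c_\rho\cap\sigma$ whenever $\sigma\in\acc c_\rho$.

\begin{lemma}\label{lem:square}
Assume $\square_{\omega_j}$ for $1\leq j<n$. For each $1\leq j\leq n$ there are clubs $C^j_\alpha\subseteq\alpha$, for $\alpha\in X_j\cup E_j$, such that $\otp C^j_\alpha\leq\omega_j$ and $C^j_\beta=C^j_\alpha\cap\beta$ whenever $\beta\in\acc C^j_\alpha$.
\end{lemma}

\begin{proof}
Let $C^n_\alpha=\alpha$. Given $j<n$ and $\alpha\in X_{j+1}$, let $\pi:\rho\to C^{j+1}_\alpha$ be the increasing enumeration. Then $\rho<\omega_{j+1}$, and we put $C^j_\alpha=\pi[c_\rho]$. A point $\beta\in\acc C^j_\alpha$ has the form $\pi(\sigma)$ with $\sigma\in\acc c_\rho$. So $C^{j+1}_\beta=\pi[\sigma]$, and $C^j_\beta=\pi[c_\sigma]=C^j_\alpha\cap\beta$.
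\end{proof}

We fix these sequences in the ground model. Note that $|C^j_\alpha|<\omega_j$ for $\alpha\in X_j$.

\subsection{Chain conditions}

We use the following standard facts without further mention. Let $\theta$ be regular and uncountable, and let $\bbB$ be a $\theta$-cc complete Boolean algebra.
\begin{itemize}
\item If $\cf\delta\geq\theta$ and $q$ forces that $\dot C$ is a club of $\delta$, then there is a ground model club which $q$ forces to be contained in $\dot C$.
\item The union of an increasing chain of complete subalgebras of $\bbB$, whose length has cofinality at least $\theta$, is a complete subalgebra.
\item If $\mu^{<\theta}=\mu$, then $\mu$ elements of $\bbB$ generate a complete subalgebra of size at most $\mu$.
\end{itemize}

\subsection{Monadic logic}

We take the monadic language of order to have set variables only. Its atomic formulas say that $X\subseteq Y$, and that some element of $X$ is below some element of $Y$. Singletons are definable, so this is equivalent to the usual language. We need Shelah's Ramsey theorem for additive colorings.

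\begin{theorem}[{\cite[Theorem 1.1]{Sh75}}]\label{thm:ramsey}
Let $\rho$ be a limit ordinal, and let $f$ map the pairs $\alpha<\beta<\rho$ to a finite set. Suppose that for $\alpha<\beta<\gamma$ the value $f(\alpha,\gamma)$ depends only on the pair $(f(\alpha,\beta),f(\beta,\gamma))$. Then $f$ is constant on the pairs from some unbounded subset of $\rho$.
\end{theorem}

\section{Uniformization on clubs}\label{sec:forcing}

In this section we construct the model. Until the end of the proof of Theorem~\ref{thm:force}, fix $1\leq k<n$ and write $\theta=\omega_k$, $E=E_k$ and $C_\delta=C^k_\delta$.

\begin{definition}\label{def:task}
A \emph{$\theta$-task} consists of functions $f:E\to\kappa\setminus\theta$ and $h:\kappa\to\theta$, and clubs $D_\delta\subseteq\delta$ for $\delta\in E$, such that
\[
 |\{f(\delta):\xi\in D_\delta\}|\leq\theta\qquad\text{for every }\xi<\kappa .
\]
A \emph{solution} consists of a function $g:\kappa\to\kappa$ and clubs $D^*_\delta\subseteq D_\delta$ such that:
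\begin{enumerate}[(S1)]
\item $g$ has constant value $f(\delta)$ on $D^*_\delta$;
\item if $\gamma<\kappa$ and $\omega<\cf\gamma<\theta$, then either $\gamma\in\acc D^*_\delta$ for some $\delta\in E$, or $h(\gamma)\leq g(\xi)<\theta$ for almost all $\xi<\gamma$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:force}
Assume $\theta^{<\theta}=\theta$ and $2^\kappa=\kappa^+$. There is a $\theta^+$-cc forcing of size $\kappa^+$ which adds no sequences of ordinals of length less than $\theta$, and which forces the following.
\begin{enumerate}[(1)]
\item Every $\theta$-task has a solution.
\item For every family $\mathcal A$ of at most $\kappa$ subsets of $\kappa$ there are pairwise disjoint sets $Z_i\subseteq\kappa$, $i<\omega$, such that for all $\delta\leq\kappa$ and $i<\omega$:
\begin{itemize}
\item if $\omega<\cf\delta\leq\theta$, then $Z_i$ is nonstationary in $\delta$;
\item if $\cf\delta>\theta$ and $A\in\mathcal A$ is stationary in $\delta$, then so is $A\cap Z_i$.
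\end{itemize}
\end{enumerate}
\end{theorem}

Here a set of ordinals of size less than $\theta$ is called closed if it contains the supremum of each of its nonempty subsets. Call $a\subseteq\kappa$ \emph{full} if
\begin{itemize}
\item $|a|<\theta$, $0\in a$, and $a$ is closed;
\item $a$ contains the predecessor of each of its successor ordinals;
\item $a$ is unbounded in each limit ordinal $\gamma\in a$ with $\cf\gamma<\theta$.
\end{itemize}
A \emph{gap} of $a$ is an ordinal $\delta\in a\cup\{\kappa\}$ with $\cf\delta\geq\theta$. For a gap $\delta$ put $m_a(\delta)=\max(a\cap\delta)$. The union of two full sets is full.

\begin{lemma}\label{lem:full}
Let $\langle a_i:i<\lambda\rangle$ be an increasing chain of full sets, where $\lambda<\theta$ is a limit ordinal, and let $a$ be the closure of $\bigcup_ia_i$. Then $a$ is full. The points of $a\setminus\bigcup_ia_i$ are exactly the ordinals $m_a(\delta)=\sup_im_{a_i}(\delta)$, where $\delta$ is a gap for which $m_{a_i}(\delta)$ is not eventually constant. Distinct gaps give distinct points.
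\end{lemma}

\begin{proof}
Let $\gamma\in a\setminus\bigcup_ia_i$, and let $\delta$ be the least element of $\{\kappa\}\cup\bigcup_ia_i$ above $\gamma$. By fullness, $\delta$ is neither a successor nor a limit of cofinality less than $\theta$. So $\delta$ is a gap, and $\gamma=\sup_im_{a_i}(\delta)$. The remaining assertions are immediate.
\end{proof}

Given a task, let $\bbQ$ consist of the pairs $(g,\langle e_\delta:\delta\in a\cap E\rangle)$ such that:
\begin{enumerate}[(Q1)]
\item $g$ is a function on a full set $a$, called the \emph{base} of the condition, and $g(\xi)\in\theta\cup\{f(\delta):\xi\in D_\delta\}$ for $\xi\in a$;
\item $e_\delta$ is a closed, possibly empty, subset of $a\cap D_\delta$ on which $g$ has constant value $f(\delta)$;
\item if $\gamma\in a$ and $\omega<\cf\gamma<\theta$, then either some $e_\delta$ is unbounded in $\gamma$, or $h(\gamma)\leq g(\xi)<\theta$ for almost all $\xi<\gamma$.
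\end{enumerate}
A condition is strengthened by extending $g$ and end-extending each $e_\delta$.

We define an iteration $\langle\bbP_\alpha:\alpha\leq\kappa^+\rangle$ whose conditions have ground model objects, and not names, as their coordinates. At stage $\beta$ we are given a $\bbP_\beta$-name for a task with $\dot D_\delta\subseteq C_\delta$ for all $\delta$. We are also given a ground model function $F_\beta:\kappa\to[\kappa]^{\leq\theta}$ such that it is forced that $\dot f(\delta)\in F_\beta(\xi)$ whenever $\xi\in\dot D_\delta$. Let $\dot\bbQ_\beta$ name the forcing for this task. Cofinalities and fullness are computed in the ground model; it will turn out that they do not change.

The members of $\bbP_\alpha$ are the functions $p$ with $\dom p\in[\alpha]^{<\theta}$ such that, for all $\beta\in\dom p$, we have $p\rest\beta\in\bbP_\beta$ and $p\rest\beta$ forces that the ground model object $p(\beta)$ belongs to $\dot\bbQ_\beta$. The order is coordinatewise. If $r\leq p\rest\beta$ in $\bbP_\beta$, then $r\cup p\rest[\beta,\alpha)$ is a condition below $p$. Hence $\bbP_\beta$ is a complete suborder of $\bbP_\alpha$.

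\begin{lemma}\label{lem:cc}
The coordinatewise union of two compatible conditions of $\bbP_\alpha$ is a common extension of them, and $\bbP_\alpha$ is $\theta^+$-cc.
\end{lemma}

\begin{proof}
Suppose that at each common coordinate of $p$ and $q$ the functions $g$ agree on their common domain, and corresponding sets $e_\delta$ are comparable under end-extension. This holds if $p$ and $q$ are compatible. The union of two such members of $\bbQ$ satisfies (Q1)--(Q3). By induction on the coordinates, the union of $p$ and $q$ is a condition below both.

A condition can be regarded as a partial function of size less than $\theta$, which sends $(0,\beta,\xi)$ to $g(\xi)$ and $(1,\beta,\delta)$ to $e_\delta$. There are at most $\theta$ possible values at each argument, because $g(\xi)\in\theta\cup F_\beta(\xi)$ and $e_\delta\in[C_\delta]^{<\theta}$. By the $\Delta$-system lemma, among $\theta^+$ conditions two agree on their common arguments.
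\end{proof}

The difficulty with closure is that a descending sequence may create a point $\sup_im_{a_i}(\delta)$, with $\cf\delta>\theta$, at which (Q3) fails. We avoid this by working inside a submodel in which such gaps stop moving.

Call $M\prec H(\chi)$ \emph{suitable} if $\theta\subseteq M$, the iteration and all its data belong to $M$, and $M$ is the union of a chain $M_0\in M_1\in\cdots$ of length $\omega$ of elementary submodels of size $\theta$. Let $\bar M$ be the closure of $M\cap\kappa$. The points of $\bar M\setminus M$ are the ordinals $\sup(M\cap\delta)$, where $\delta\in M$, $\delta\leq\kappa$ and $\cf\delta>\theta$. They all have cofinality $\omega$. Since $M$ is unbounded in each limit $\gamma\in\bar M$ with $\cf\gamma<\theta$, every subset of $\bar M$ of size less than $\theta$ is contained in a full subset of $\bar M$.

An \emph{$M$-condition} is a condition $p$ with $\dom p\subseteq M$, all of whose bases are subsets of $\bar M$. It is \emph{anchored} if, at every coordinate and for every gap $\delta$ of the base $a$,
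\[
 m_a(\delta)=
 \begin{cases}
 \max e_\delta&\text{if }\cf\delta=\theta,\\
 \sup(M\cap\delta)&\text{if }\cf\delta>\theta.
 \end{cases}
\]

\begin{lemma}\label{lem:closure}
A descending sequence of anchored $M$-conditions in $\bbP_\alpha$, of length less than $\theta$, has an anchored lower bound in $\bbP_\alpha$.
\end{lemma}

\begin{proof}
At each coordinate take the union and close the base. By Lemma~\ref{lem:full} and anchoring, every new point has the form $\gamma_\delta=\sup\bigcup_ie^i_\delta$ for a unique gap $\delta\in E$. Add $\gamma_\delta$ to $\bigcup_ie^i_\delta$, and give it the value that $g$ has on this set. For the other $\delta\in E$ in the base, the sets $e^i_\delta$ are eventually constant.

Any condition forcing that the terms of the sequence lie in $\dot\bbQ_\beta$ forces the same of the result. Indeed, $\dot D_\delta$ is closed, and the first alternative of (Q3) holds at $\gamma_\delta$. By induction on the coordinates we obtain a condition. It is an anchored lower bound.
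\end{proof}

\begin{lemma}\label{lem:dense}
Every $M$-condition $p\in\bbP_\alpha$ has an anchored extension in $\bbP_\alpha$. Suppose in addition that $\alpha=\beta+1$ with $\beta\in M$, and that finitely many points of $M\cap\kappa$ outside the base of $p(\beta)$ are given. Then we can put these points into the base at $\beta$, with prescribed $g$-values below $\theta$.
\end{lemma}

\begin{proof}
We argue by induction on $\alpha$. First we note a consequence of the lemma for $\bbP_\beta$.
\begin{quote}
$(*)_\beta$\quad Given an $M$-condition $r\in\bbP_\beta$ and fewer than $\theta$ maximal antichains of $\bbP_\beta$, each belonging to $M$, some anchored extension of $r$ lies below a member of each antichain.
\end{quote}
Indeed, by Lemma~\ref{lem:cc} these antichains are subsets of $M$, so they consist of $M$-conditions. We treat them one at a time: take the union with a compatible member of the next antichain, and extend it to an anchored condition. At limits use Lemma~\ref{lem:closure}.

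Suppose $\alpha$ is a limit. We may assume that $\dom p$ is unbounded in $\alpha$, so $\cf\alpha<\theta$. Take an increasing cofinal sequence $\langle\alpha_i:i<\cf\alpha\rangle$. By the induction hypothesis and Lemma~\ref{lem:closure}, build a descending sequence of anchored conditions $q_i\in\bbP_{\alpha_i}$ with $q_i\leq p\rest\alpha_i$. An anchored lower bound of this sequence is as required.

Suppose $\alpha=\beta+1$. We may assume that $\beta\in M$. Let $p(\beta)=(g,\bar e)$ have base $a$, where $a=\emptyset$ if $\beta\notin\dom p$. Let $a_0\subseteq\bar M$ be a full set containing $a$ and the given points, and let $r_0\leq p\rest\beta$ be anchored. Construct anchored conditions $r_0\geq r_1\geq\cdots$ in $\bbP_\beta$ and full sets $a_0\subseteq a_1\subseteq\cdots\subseteq\bar M$ such that:
\begin{itemize}
\item $r_{l+1}$ decides $\dot f$ and $\dot h$ at the points of $a_l\cap M$;
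\item for $\delta\in a_l\cap E$, the set $a_{l+1}$ has a point in $(m_{a_l}(\delta),\delta)$ which $r_{l+1}$ forces into $\dot D_\delta$;
\item for every other gap $\delta$ of $a_l$, we have $\sup(M\cap\delta)\in a_{l+1}$.
\end{itemize}
This is possible by $(*)_\beta$. For the second clause, note that $\delta\in M$ and $C_\delta\subseteq M$, and decide the least point of $\dot D_\delta$ above a large point of $C_\delta$.

Let $r$ be an anchored lower bound of the $r_l$, and let $a'$ be the closure of $\bigcup_la_l$. The points of $a'\setminus\bigcup_la_l$ are the ordinals $\gamma_\delta=m_{a'}(\delta)$ for $\delta\in a'\cap E$. They have cofinality $\omega$, and $r$ forces $\gamma_\delta\in\dot D_\delta$. Let $\rho<\theta$ bound the decided values of $\dot h$. Put $e'_\delta=e_\delta\cup\{\gamma_\delta\}$, where $e_\delta=\emptyset$ for $\delta\notin a$. Extend $g$ to $g'$ on $a'$ as follows. The point $\gamma_\delta$ gets the decided value of $\dot f(\delta)$, the given points get their prescribed values, and all other new points get the value $\rho$.

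Only (Q3) needs checking. Let $\gamma\in a'$ with $\omega<\cf\gamma<\theta$. If $\gamma\in a$, then (Q3) is inherited from $p(\beta)$. Otherwise $a$ is bounded in $\gamma$, and $\gamma\in a_l$ for some $l$. Then $g'$ has value $\rho$ on a tail of the club $a_l\cap\gamma$. Thus $r$ followed by $(g',\bar e')$ is an anchored extension of $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:force}]
Each $\bbP_\alpha$ has size at most $\kappa^+$. By Lemma~\ref{lem:cc}, every subset of $\kappa$ in the final extension appears at a stage below $\kappa^+$, and every name for a task has a function $F_\beta$ as required. Replacing $D_\delta$ by $D_\delta\cap C_\delta$ only makes a task harder. So by the usual bookkeeping we can treat every task of the final extension at unboundedly many stages.

A condition and fewer than $\theta$ maximal antichains all belong to some suitable $M$. By $(*)_{\kappa^+}$, no sequences of length less than $\theta$ are added. By Lemma~\ref{lem:dense}, any two ordinals $\xi<\delta<\kappa$ can be put into the base at a given coordinate, and for $\delta\in E$ anchoring then gives $\max e_\delta\geq\xi$. So the generic function $g$ is total, and the unions $D^*_\delta$ of the sets $e_\delta$ are clubs. This proves (1).

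For (2), take a stage $\beta$ by which $\mathcal A$ has appeared and at which the task has $h(\gamma)=\omega$ for all $\gamma$. Let $g$ be added at this stage, and put $Z_i=g^{-1}\{i\}$. The first requirement follows from (S1) and (S2). By Lemma~\ref{lem:dense} and density, $Z_i$ meets every subset of $\kappa$ of size at least $\theta$ in the $\bbP_\beta$-extension. This includes $A\cap C$ whenever $A\in\mathcal A$ is stationary in $\delta$, $\cf\delta>\theta$, and $C$ is a ground model club of $\delta$. By the chain condition, $A\cap Z_i$ is stationary in $\delta$.
\end{proof}

We now define the model. Let $V_n$ be a ground model as in Theorem~\ref{thm:main}; here the subscripts index models, not ranks. For $k=n-1,\dots,1$, in this order, let $V_k$ be the extension of $V_{k+1}$ given by Theorem~\ref{thm:force} for $\theta=\omega_k$. Finally, let $V_0=V_1[z]$, where $z:\kappa^+\to\omega$ is generic for finite partial functions.

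All these models have the same cofinalities and satisfy $2^\kappa=\kappa^+$. For $k\geq1$, the model $V_k$ has the same sequences of ordinals of length less than $\omega_k$ as $V_n$. Hence
\[
 V_k\models\omega_j^{<\omega_k}=\omega_j\qquad(k\leq j\leq n),
\]
and the hypotheses of Theorem~\ref{thm:force} hold at every step. For $i<k$, the model $V_i$ is an $\omega_k$-cc extension of $V_k$.

\begin{lemma}\label{lem:bound}
Let $1\leq k<j\leq n$. The following holds in $V_k$. Given clubs $D_\delta\subseteq\delta$ for $\delta\in E_j$ and a function $h:E_k\to\omega_j$, there is $b:\kappa\to\omega_j$ such that every $\gamma\in E_k\setminus\bigcup_\delta D_\delta$ satisfies $b(\xi)\geq h(\gamma)$ for almost all $\xi<\gamma$.
\end{lemma}

\begin{proof}
If $j=n$, let $b(\xi)$ bound the values of $h$ below the least point of $D_\kappa$ above $\xi$. Let $j<n$. By the $\omega_j$-cc we may shrink the clubs and increase $h$ so that the sequence of clubs and $h$ lie in $V_j$. Extend $h$ to $\kappa$, and solve the resulting $\omega_j$-task with $f$ constant. Let $b$ agree with $g$ wherever $g(\xi)<\omega_j$, and apply (S2).
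\end{proof}

\section{Predictable sets}\label{sec:predict}

In this section we show that a coloring in $V_0$ can be uniformized when it has no local obstruction, and we analyze these obstructions. From now on we work in $V_0$. For $1\leq k<n$ write $V_0=V_k[G_k]$, where $G_k$ is generic for an $\omega_k$-cc complete Boolean algebra $\bbB_k\in V_k$. When we discuss subsets of $E_k$, Boolean values are taken in $\bbB_k$.

Let $1\leq k<j\leq n$ and $\delta\in E_j$. A function $u\in V_k$ with domain $E_k$ is \emph{thin at $\delta$} if, in $V_k$, it is not injective on any stationary subset of $\delta$.

\begin{lemma}\label{lem:thin}
Work in $V_k$, and let $C\subseteq\delta$ be a club of order type $\omega_j$.
\begin{enumerate}[(1)]
\item If $u$ is thin at $\delta$, then $u(\gamma)\in u[C\cap\gamma]$ for almost all $\gamma\in E_k\cap\delta$.
\item Suppose that there are sets $F(\xi)$ of size less than $\omega_j$ such that $u(\gamma)\in\bigcup_{\xi\in C\cap\gamma}F(\xi)$ for almost all $\gamma\in E_k\cap\delta$. Then $u$ is thin at $\delta$.
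\item If $\lambda<\omega_k$ and each $u_i$, $i<\lambda$, is thin at $\delta$, then so is every function of the form $\gamma\mapsto\Phi(\langle u_i(\gamma):i<\lambda\rangle)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), note that $u$ is injective on the set of exceptions in $C$. Clause (2) follows from Fodor's lemma. For (3), apply (1) and then (2) with $F(\xi)=\Phi[\prod_iu_i[C\cap\xi]]$, using $\cf\gamma>\lambda$ and $\omega_{j-1}^{<\omega_k}=\omega_{j-1}$.
\end{proof}

\begin{definition}\label{def:predictable}
Let $\delta\in E_j$ with $j\geq1$. A set $U$ of ordinals is \emph{predictable at $\delta$} if for every $1\leq k<j$ there is $u:E_k\to\bbB_k$ in $V_k$, thin at $\delta$, such that
\[
 \gamma\in U\iff u(\gamma)\in G_k\qquad\text{for almost all }\gamma\in E_k\cap\delta .
\]
It is \emph{$j$-predictable} if it is predictable at every $\delta\leq\kappa$ of cofinality at least $\omega_j$, and \emph{predictable} if it is $1$-predictable. A function with finite range has one of these properties if all its fibers do.
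\end{definition}

Nothing is required of $U\cap E_0$. By Lemma~\ref{lem:thin}(3), the sets predictable at $\delta$ form a Boolean algebra. It contains the sets nonstationary in $\delta$. A subset of $E_k$ which belongs to $V_k$ is predictable.

\begin{lemma}\label{lem:trace}
For every $A\subseteq\kappa$ the set $d_1(A)$ is predictable. Hence every $j$-clopen set is predictable.
\end{lemma}

\begin{proof}
Fix $k$, $\delta$ and $C\in V_k$ as in Lemma~\ref{lem:thin}. Let $F(\xi)$ be the complete subalgebra generated by the values $\bv{\eta\in\dot A}$, $\eta\in C\cap\xi$. Then $|F(\xi)|<\cf\delta$. For $\gamma\in E_k\cap\acc C$ we have
\[
 \bv{\gamma\in d_1(\dot A)}=\bigwedge_D\bigvee_{\eta\in D}\bv{\eta\in\dot A},
\]
where $D$ ranges over the clubs of $\gamma$ in $V_k$ contained in $C$. This value lies in the complete subalgebra $\bigcup_{\xi\in C\cap\gamma}F(\xi)$, so Lemma~\ref{lem:thin}(2) applies. If $Y$ is $j$-clopen, then $Y\setminus E_0=d_1(Y)\cap X_j$.
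\end{proof}

\begin{lemma}\label{lem:envelope}
Let $1\leq j\leq n$ and $U\subseteq X_j$. There is a $j$-predictable set $\bar U$ with $U\subseteq\bar U\subseteq X_j$ and $\bar U\cap E_0=U\cap E_0$, which has the following property. If $\delta\leq\kappa$, $\omega<\cf\delta\leq\omega_j$, $K$ is predictable at $\delta$, and $K\cap U$ is nonstationary in $\delta$, then $K\cap\bar U$ is nonstationary in $\delta$.
\end{lemma}

\begin{proof}
We may assume that $U\subseteq E_k$, where $1\leq k<j$. Put $u(\gamma)=\bv{\gamma\in\dot U}$ for $\gamma\in E_k$. For $\alpha\in X_j\cup E_j$, let $\bbB(\alpha)$ be the complete subalgebra generated by $u[C^j_\alpha]$. It has size less than $\omega_j$ if $\alpha\in X_j$. If $\cf\alpha\geq\omega_k$, then by coherence
\begin{equation}\label{eq:union}
 \bbB(\alpha)=\bigcup\{\bbB(\xi):\xi\in\acc C^j_\alpha\},
\end{equation}
and the union is increasing. Let $\bar u(\gamma)$ be the least element of $\bbB(\gamma)$ above $u(\gamma)$, and let $\bar U=\{\gamma\in E_k:\bar u(\gamma)\in G_k\}$.

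By \eqref{eq:union}, $\bar u(\gamma)\in\bbB(\xi)$ for almost all $\xi<\gamma$. So Lemma~\ref{lem:thin}(2) shows that $\bar U$ is $j$-predictable.

Now let $\delta$ and $K$ be as in the statement. We may assume that $\cf\delta>\omega_k$. Let $v$ be a function, thin at $\delta$, which represents $K\cap E_k$. There are $q\in G_k$ and a club $C\subseteq\acc C^j_\delta$ in $V_k$, of order type $\cf\delta$, such that
\[
 q\wedge v(\gamma)\wedge u(\gamma)=0\qquad(\gamma\in C\cap E_k).
\]
Let $w(\gamma)$ be the least element of $\bbB(\delta)$ above $q\wedge v(\gamma)$. For $\gamma\in C\cap E_k$ we have $u(\gamma)\in\bbB(\delta)$, and so $w(\gamma)\wedge u(\gamma)=0$. The function $w$ is thin at $\delta$. By Lemma~\ref{lem:thin}(1) and \eqref{eq:union}, almost all $\gamma\in E_k\cap\delta$ satisfy
\[
 w(\gamma)\in w[C\cap\gamma]\subseteq\bbB(\gamma).
\]
For these $\gamma$ we get $w(\gamma)\wedge\bar u(\gamma)=0$, and therefore $q\wedge v(\gamma)\wedge\bar u(\gamma)=0$.
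\end{proof}

In particular, for $\delta\in E_j$ the set $\bar U\cap\delta$ is the least set, modulo $\NS_\delta$, which contains $U\cap\delta$ and is predictable at $\delta$. We call it the \emph{cover} of $U$ at $\delta$ and write $\cov_\delta(U)$. Modulo $\NS_\delta$, covers commute with finite unions, and
\[
 \cov_\delta(K\cap U)=K\cap\cov_\delta(U)\qquad\text{if $K$ is predictable at $\delta$.}
\]
The lemma also says that $\cov_\gamma(U)=\cov_\gamma(\bar U)$ for all $\gamma\in X_j\setminus E_0$.

The next two lemmas provide two different ways of splitting a set.

\begin{lemma}\label{lem:twins}
Let $1\leq k<j\leq n$, $U\subseteq E_k$ and $1\leq r<\omega$. There is a partition of $E_k$ into $(j+1)$-predictable sets $W_0,\dots,W_{r-1}$ such that $\cov_\delta(U\cap W_i)=\cov_\delta(U)$ for all $i<r$ and $\delta\in E_j$.
\end{lemma}

\begin{proof}
The algebra $\bbB_k$ is the completion of a product whose second factor is the forcing that adds $z$. Write each $b\in\bbB_k$ as the join of an antichain in this product. Let $s(b)\subseteq\kappa^+$ be the set of coordinates of $z$ mentioned in that antichain, so $|s(b)|<\omega_k$. If $b_1\wedge b_2\wedge b_3\neq0$ and $\zeta\notin s(b_1)\cup s(b_2)\cup s(b_3)$, then this meet is compatible with every value of $z(\zeta)$.

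Put $u(\gamma)=\bv{\gamma\in\dot U}$, and choose $\beta<\kappa^+$ above all the sets $s(u(\gamma))$. Let $\zeta(\gamma)=\beta+\otp C^j_\gamma$ and
\[
 W_i=\{\gamma\in E_k:z(\zeta(\gamma))\equiv i\pmod r\}.
\]
The function $\gamma\mapsto\bv{\gamma\in\dot W_i}$ takes at most $\omega_j$ values. Hence $W_i$ is $(j+1)$-predictable.

Let $\delta\in E_j$, and suppose that $K$ is predictable at $\delta$, as witnessed on $E_k$ by $v$, and that $K\cap U\cap W_i$ is nonstationary in $\delta$. Take $q\in G_k$ and a club $C\subseteq\acc C^j_\delta$ in $V_k$ such that
\[
 q\wedge v(\gamma)\wedge u(\gamma)\wedge\bv{\gamma\in\dot W_i}=0\qquad(\gamma\in C\cap E_k).
\]
The function $\zeta$ is injective on $C\cap E_k$. So for almost all $\gamma$, the ordinal $\zeta(\gamma)$ lies outside $s(q)$ and outside $s(b)$ for every $b\in v[C\cap\gamma]$. By Lemma~\ref{lem:thin}(1), this includes $b=v(\gamma)$ for almost all $\gamma$. For these $\gamma$ it follows that $q\wedge v(\gamma)\wedge u(\gamma)=0$. Thus $K\cap U$ is nonstationary in $\delta$.
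\end{proof}

\begin{lemma}\label{lem:reserve}
Let $0\leq k<n$, and let finitely many subsets of $\kappa$ be given. There are pairwise disjoint sets $Z_i\subseteq\kappa$, $i<\omega$, such that:
\begin{enumerate}[(1)]
\item $Z_i\cap E_k$ is predictable;
\item if $k\geq1$, then $Z_i$ is nonstationary in every $\gamma\in E_k$;
\item if one of the given sets $A$ is stationary in $\delta\leq\kappa$, where $\cf\delta>\omega_k$, then so is $A\cap Z_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k=0$. Choose $\beta<\kappa^+$ such that the given sets lie in $V_1[z\rest\beta]$, and put $Z_i=\{\xi<\kappa:z(\beta+\xi)=i\}$. This set meets every infinite subset of $\kappa$ in $V_1[z\rest\beta]$. Since every club of $\delta$ contains one from $V_1$, we get (3).

Let $k\geq1$. The values $\bv{\xi\in\dot A}$, for $\xi<\kappa$ and the given sets $A$, generate a complete subalgebra $\bbB$ of size at most $\kappa$. For $q\in\bbB$ put $A_q=\{\xi:q\wedge\bv{\xi\in\dot A}\neq0\}$. Apply Theorem~\ref{thm:force}(2) in $V_k$ to the sets $A_q$. Clauses (1) and (2) are clear. Suppose that $A$ is stationary in $\delta$, but $A\cap Z_i\cap C=\emptyset$ for a club $C\in V_k$ of $\delta$. The Boolean value $q$ of this equation lies in $\bbB\cap G_k$. Then $A_q\supseteq A$ is stationary in $\delta$ and disjoint from $Z_i\cap C$, a contradiction.
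\end{proof}

We come to the main result of this section.

\begin{theorem}\label{thm:separate}
Let $1\leq k<n$, and let $T_v$, $v\in I$, be finitely many pairwise disjoint predictable subsets of $E_k$. Suppose that $O_v\subseteq X_k$ contains a club of every $\gamma\in T_v$. Then there are pairwise disjoint $k$-clopen sets $Y_v\subseteq O_v$ such that $Y_v$ contains a club of every $\gamma\in T_v$.
\end{theorem}

\begin{proof}
After adding one more index, we may assume that the $T_v$ partition $E_k$. Let $q\in G_k$ force the hypotheses. In $V_k$ define
\[
 f(\gamma)=\langle q\wedge\bv{\gamma\in\dot T_v}:v\in I\rangle\qquad(\gamma\in E_k).
\]
Points in different sets $T_v$ have different values under $f$. We work in $V_k$ until the last paragraph.

First, $f$ is thin at every $\delta\leq\kappa$ with $\cf\delta>\omega_k$. To see this, take a maximal antichain below $q$, each of whose members decides thin functions and a club in $V_k$ witnessing that the $\dot T_v$ are predictable at $\delta$. The antichain has size less than $\omega_k$. On the intersection of the clubs, $f(\gamma)$ is determined by the values of these thin functions at $\gamma$. So Lemma~\ref{lem:thin}(3) applies.

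Say that $f$ is \emph{$j$-covered} if there are sets $F(\xi)$, $\xi<\kappa$, of size at most $\omega_j$, such that for every $\gamma\in E_k$ we have $f(\gamma)\in F(\xi)$ for almost all $\xi<\gamma$. Clearly $f$ is $n$-covered. Suppose that $F$ witnesses that $f$ is $j$-covered, where $j>k$. We show that $f$ is $(j-1)$-covered.

Enumerate $F(\xi)$, which we may take to be nonempty, as $\{x(\xi,i):i<\omega_j\}$. Since $\cf\gamma<\omega_j$, there is $h(\gamma)<\omega_j$ such that $f(\gamma)\in\{x(\xi,i):i<h(\gamma)\}$ for almost all $\xi<\gamma$. For $\delta\in E_j$, Lemma~\ref{lem:thin}(1) gives a club $D_\delta\subseteq\acc C^j_\delta$ such that $f(\gamma)\in f[C^j_\gamma]$ for all $\gamma\in D_\delta\cap E_k$. Let $b$ be given by Lemma~\ref{lem:bound}. For $\xi\in X_j$ put
\[
 F'(\xi)=f[C^j_\xi]\cup\{x(\xi,i):i<b(\xi)\},
\]
and let $F'(\xi)=\emptyset$ otherwise. Then $|F'(\xi)|\leq\omega_{j-1}$. If $\gamma\in\bigcup_\delta D_\delta$, then $f(\gamma)\in f[C^j_\xi]$ for a tail of $\xi\in\acc C^j_\gamma$. If not, then $f(\gamma)$ lies in the second part of $F'(\xi)$ for almost all $\xi<\gamma$. So $F'$ is as required.

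It follows that $f$ is $k$-covered, say by $F$. For $\gamma\in E_k$ choose a club $D_\gamma\subseteq\gamma$ such that $f(\gamma)\in F(\xi)$ for all $\xi\in D_\gamma$, and such that $q$ forces $D_\gamma\subseteq\dot O_v$ for the $v$ with $\gamma\in\dot T_v$. Rename the values of $f$ injectively by ordinals in $\kappa\setminus\omega_k$. Together with a constant function $h$, this gives an $\omega_k$-task. Let $g$ and $\langle D^*_\gamma\rangle$ be a solution.

In $V_0$ put $Y_v=\bigcup_{\gamma\in T_v}\acc D^*_\gamma$. Then $Y_v\subseteq O_v$, and these sets are pairwise disjoint by (S1). Let $\xi\in X_k\setminus E_0$. If $\xi\in\acc D^*_\gamma$ with $\gamma\in T_v$, then $Y_v$ contains $\xi$ and a club of $\xi$. If there is no such $\gamma$, then by (S2) almost all points below $\xi$ have $g$-value less than $\omega_k$, and so they lie in no $Y_v$. Hence each $Y_v$ is $k$-clopen.
\end{proof}

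\section{Patterns}\label{sec:patterns}

In this section we define the finite invariant of a coloring. It records which colors are stationary, which colors have overlapping covers, and, recursively, what happens at the points of reflection.

All sets of colors are finite and nonempty. Let $\Sigma^+$ be the set of nonempty subsets of $\Sigma$. A map $\varphi:\Sigma'\to\Sigma$ induces a map $\varphi^+:\Sigma'^+\to\Sigma^+$, given by $\varphi^+(B)=\varphi[B]$.

\begin{definition}\label{def:pattern}
Types and patterns are defined by recursion on their level.
\begin{enumerate}[(1)]
\item A \emph{pattern of level $j$ over $\Sigma$} is a set of types over $\Sigma^+$ of levels less than $j$. The only pattern of level $0$ is $\emptyset$.
\item A \emph{type of level $k$ over $\Sigma$} is a triple $(k,a,P)$, where $a\in\Sigma$ and $P$ is a pattern of level $k$ over $\Sigma$.
\item A map $\varphi$ of colors acts by $\varphi(k,a,P)=(k,\varphi(a),\varphi P)$ and $\varphi P=\{\varphi^+t:t\in P\}$.
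\end{enumerate}
\end{definition}

For a pattern $Q$ over $\Sigma^+$, let $Q^\flat$ be the pattern over $\Sigma$ obtained by applying the union map $\Sigma^{++}\to\Sigma^+$ to each type in $Q$. The \emph{instances} of a type $(k,B,Q)$ over $\Sigma^+$ are the types $(k,b,Q^\flat)$ with $b\in B$. For a pattern $P$ over $\Sigma$, let $\Inst(P)$ be the set of instances of its members. This is a set of types over $\Sigma$.

\begin{definition}\label{def:admissible}
A set $\calT$ of types is \emph{closed} if $\Inst(P)\subseteq\calT$ whenever $(k,a,P)\in\calT$. A type $(k,a,P)$ is \emph{admissible} if $P$ is. A pattern $P$ of level $j$ is \emph{admissible} if:
\begin{enumerate}[(1)]
\item $P$ is a closed set of admissible types;
\item $P$ contains a type of every level less than $j$;
\item $B$ is a singleton whenever $(0,B,\emptyset)\in P$.
\end{enumerate}
\end{definition}

There are finitely many patterns of each level over $\Sigma$, and all the above notions are computable.

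Let $c:X_j\to\Sigma$, where $1\leq j\leq n$. Apply Lemma~\ref{lem:envelope} to each fiber $U_a=c^{-1}\{a\}$, and put
\[
 \hat c(\alpha)=\{a\in\Sigma:\alpha\in\bar U_a\}.
\]
We call $\hat c:X_j\to\Sigma^+$ a \emph{$j$-envelope} of $c$. It is $j$-predictable, we have $c(\alpha)\in\hat c(\alpha)$, and $\hat c(\alpha)=\{c(\alpha)\}$ on $E_0$. For $\delta\in E_j$ and almost all $\alpha<\delta$,
\begin{equation}\label{eq:cover}
 \hat c(\alpha)=\{a\in\Sigma:\alpha\in\cov_\delta(c^{-1}\{a\})\}.
\end{equation}
Any function satisfying \eqref{eq:cover} for almost all $\alpha<\delta$ is called a \emph{cover coloring} of $c$ at $\delta$.

\begin{definition}\label{def:realpattern}
For $\delta\in E_j$ we define the pattern $P_\delta(c)$ and the type $\tp_c(\delta)=(j,c(\delta),P_\delta(c))$ by recursion on $j$. For $j=0$ let $P_\delta(c)=\emptyset$. For $j\geq1$, take a cover coloring $\hat c$ of $c$ at $\delta$, and let $P_\delta(c)$ be the set of values which $\tp_{\hat c}$ takes on a stationary subset of $\delta$.
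\end{definition}

By induction on $j$, the pattern $P_\delta(c)$ does not depend on the choice of $\hat c$, and depends only on the restriction of $c$ to a club of $\delta$. So it makes sense whenever $\dom c$ contains such a club. In particular, a coloring of a $j$-clopen set $Y$ has a type at every point of $Y$. Since there are finitely many types, $\tp_{\hat c}(\alpha)\in P_\delta(c)$ for almost all $\alpha<\delta$.

\begin{lemma}\label{lem:patterns}
Let $\delta\in E_j$ with $j\geq1$.
\begin{enumerate}[(1)]
\item If $\pi:\delta'\to\delta$ is increasing, continuous and cofinal, then $P_{\delta'}(c\circ\pi)=P_\delta(c)$.
\item $P_\delta(\varphi\circ c)=\varphi P_\delta(c)$ for every map $\varphi$ of colors.
\item For $c:X_j\to\Sigma$, the function $\gamma\mapsto P_\gamma(c)$ on $E_j$ is predictable.
\item $\Inst(P_\delta(c))$ is the set of values which $\tp_c$ takes on a stationary subset of $\delta$.
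\item $P_\delta(c)$ is admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
We argue by induction on $j$.

(1) On a club, $\pi$ agrees with the order isomorphism from $C^j_{\delta'}$ to $C^j_\delta$, which lies in $V_n$. So it preserves stationarity, predictability and covers. It preserves types at limit ordinals by the induction hypothesis.

(2) Covers commute with finite unions, so $\varphi^+\circ\hat c$ is a cover coloring of $\varphi\circ c$. Apply the induction hypothesis.

(3) For a $j$-envelope $\hat c$, we have $t\in P_\gamma(c)$ if and only if $\gamma\in d_1(\{\alpha\in X_j:\tp_{\hat c}(\alpha)=t\})$. Apply Lemma~\ref{lem:trace}.

(4) Let $\hat c$ be a $j$-envelope of $c$. We first show that $\tp_c(\gamma)$ is an instance of $\tp_{\hat c}(\gamma)$ for every $\gamma\in X_j$. This is clear on $E_0$. Otherwise let $e$ be a cover coloring of $\hat c$ at $\gamma$. Modulo $\NS_\gamma$,
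\[
 \cov_\gamma(U_a)=\cov_\gamma(\bar U_a)=\bigcup_{B\ni a}\cov_\gamma(\hat c^{-1}\{B\})=\Bigl\{\alpha<\gamma:a\in\bigcup e(\alpha)\Bigr\}.
\]
So $\alpha\mapsto\bigcup e(\alpha)$ is a cover coloring of $c$ at $\gamma$, and (2) gives $P_\gamma(c)=P_\gamma(\hat c)^\flat$. It follows that almost all $\gamma<\delta$ satisfy $\tp_c(\gamma)\in\Inst(P_\delta(c))$.

Conversely, let $(k,B,Q)\in P_\delta(c)$ and $b\in B$. The set $K$ on which $\tp_{\hat c}$ has this value is stationary in $\delta$, and by (3) it is predictable at $\delta$. Since $K\subseteq\bar U_b$, the set $K\cap U_b$ is stationary in $\delta$. On it, $\tp_c$ has value $(k,b,Q^\flat)$.

(5) Only closure needs proof. Let $(k,B,Q)\in P_\delta(c)$ and $t\in\Inst(Q)$. There are stationarily many $\gamma<\delta$ with $P_\gamma(\hat c)=Q$. By (4) applied to $\hat c$, the set on which $\tp_{\hat c}$ has value $t$ is stationary in each such $\gamma$. Hence it is stationary in $\delta$.
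\end{proof}

\section{The lifting theorem}\label{sec:lifting}

In this section we show that admissibility is the only constraint on the refinements of a coloring.

\begin{theorem}\label{thm:lift}
Let $1\leq j\leq n$, $c:\omega_j\to\Sigma$ and $\varphi:\Sigma'\to\Sigma$. Let $P'$ be an admissible pattern of level $j$ over $\Sigma'$ with $\varphi P'=P_{\omega_j}(c)$. Then there is a $\Sigma'$-coloring $c'$ of a club of $\omega_j$ such that $\varphi\circ c'=c$ on this club and $P_{\omega_j}(c')=P'$.
\end{theorem}

The induction requires a statement about all points below $\kappa$ at once. For $1\leq j\leq n$, let $\mathrm{Lift}_j$ be the following assertion.

\begin{quote}
Let $Y$ be $j$-clopen, let $c:Y\to\Sigma$ be $j$-predictable, and let $\varphi:\Sigma'\to\Sigma$. Let $\calT$ be a closed set of admissible types over $\Sigma'$ of levels less than $j$, such that $\tp_c(\alpha)\in\varphi[\calT]$ for all $\alpha\in Y$. Then there is a $j$-predictable $c':Y\to\Sigma'$ such that:
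\begin{enumerate}[(L1)]
\item $\varphi\circ c'=c$, and $\tp_{c'}(\alpha)\in\calT$ for all $\alpha\in Y$;
\item if $t\in\calT$, $\delta\leq\kappa$, $\cf\delta\geq\omega_j$, and $\{\alpha\in Y:\tp_c(\alpha)=\varphi t\}$ is stationary in $\delta$, then so is $\{\alpha\in Y:\tp_{c'}(\alpha)=t\}$.
\end{enumerate}
\end{quote}

\begin{lemma}\label{lem:step}
Assume $\mathrm{Lift}_k$. Let $c:X_k\to\Sigma$ have $k$-envelope $\hat c$, let $\varphi:\Sigma'\to\Sigma$, and let $P'$ be an admissible pattern of level $k$ over $\Sigma'$. Let $Y$ be a $k$-clopen set on which $\tp_{\hat c}$ takes values in $\varphi P'$. Then there is $c':Y\to\Sigma'$ with $\varphi\circ c'=c\rest Y$ such that:
\begin{enumerate}[(1)]
\item $P_\delta(c')=P'$ whenever $\delta\in E_k$, $Y$ contains a club of $\delta$, and $P_\delta(c)=\varphi P'$;
\item if $c$ is $(k+1)$-predictable, then so is $c'$.
\end{enumerate}
\end{lemma}

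\begin{proof}
Apply $\mathrm{Lift}_k$ to $\hat c\rest Y$, $\varphi^+$ and $\calT=P'$. We get a $k$-predictable $e:Y\to\Sigma'^+$ with $\varphi[e(\alpha)]=\hat c(\alpha)$. We shall choose $c'(\alpha)\in e(\alpha)$ with $\varphi(c'(\alpha))=c(\alpha)$.

On $E_0$ the set $e(\alpha)$ is a singleton, because $P'$ is admissible, and we take its element. For $1\leq i<k$, $B\in\Sigma'^+$ and $a\in\varphi[B]$, consider
\[
 \{\alpha\in Y\cap E_i:e(\alpha)=B\text{ and }c(\alpha)=a\}.
\]
By Lemma~\ref{lem:twins}, split this set into pieces indexed by $b\in B\cap\varphi^{-1}\{a\}$, each having the same cover as the whole set at every $\delta\in E_k$. Let $c'$ have value $b$ on the piece indexed by $b$. The partitions used are $(k+1)$-predictable, which gives (2).

Let $\delta$ be as in (1), and let $b\in B$. The set $e^{-1}\{B\}$ is predictable at $\delta$, and below $\delta$ it is contained in the cover of $c^{-1}\{\varphi(b)\}$. So, modulo $\NS_\delta$,
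\[
 \cov_\delta\bigl(e^{-1}\{B\}\cap c'^{-1}\{b\}\bigr)=\cov_\delta\bigl(e^{-1}\{B\}\cap c^{-1}\{\varphi(b)\}\bigr)=e^{-1}\{B\}\cap\delta .
\]
Taking the union over $B\ni b$, we see that $e$ is a cover coloring of $c'$ at $\delta$. By (L1), $P_\delta(c')\subseteq P'$. If $t\in P'$, then $\varphi^+t\in P_\delta(c)$, so (L2) gives $t\in P_\delta(c')$.
\end{proof}

\begin{proposition}\label{prop:lift}
$\mathrm{Lift}_j$ holds for $1\leq j\leq n$.
\end{proposition}

\begin{proof}
Write $j=k+1$, and assume $\mathrm{Lift}_k$ if $k\geq1$. Let $Y$, $c$, $\varphi$ and $\calT=\{t_0,\dots,t_{m-1}\}$ be given. Extend $c$ to $X_j$ by a constant. The extension is still $j$-predictable, by Lemma~\ref{lem:trace}. Apply Lemma~\ref{lem:reserve}, with this $k$, to the fibers of $\tp_c\rest Y$, and obtain sets $Z_i$.

\emph{Step 1: the points of cofinality $\omega_k$.} To each $\gamma\in Y\cap E_k$ we assign a type $t\in\calT$ with $\varphi t=\tp_c(\gamma)$. If $\gamma\in Z_i$ and $\varphi t_i=\tp_c(\gamma)$, we assign $t_i$. Otherwise we assign the first suitable type. For each $v=(k,a_v,P_v)\in\calT$ of level $k$, let $T_v$ be the set of points assigned $v$, and let $c'$ have value $a_v$ on $T_v$.

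The sets $T_v$ are predictable, by the hypothesis on $c$ and Lemmas~\ref{lem:reserve}(1) and \ref{lem:patterns}(3). Once we arrange that $P_\gamma(c')=P_v$ for $\gamma\in T_v$, clause (L1) will hold on $E_k$, and (L2) for types of level $k$ will follow from Lemma~\ref{lem:reserve}(3). If $k=0$, nothing remains to be done. So let $k\geq1$.

\emph{Step 2: neighborhoods of these points.} Let $\hat c$ be a $k$-envelope of $c\rest X_k$, and put
\[
 O_v=\{\alpha\in(Y\cap X_k)\setminus Z_0:\tp_{\hat c}(\alpha)\in\varphi P_v\}.
\]
For $\gamma\in T_v$ we have $P_\gamma(c)=\varphi P_v$, and $Z_0$ is nonstationary in $\gamma$. So $O_v$ contains a club of $\gamma$. Theorem~\ref{thm:separate} gives pairwise disjoint $k$-clopen sets $Y_v\subseteq O_v$ with the same property. By Lemma~\ref{lem:step} there are $j$-predictable colorings $c_v:Y_v\to\Sigma'$ with $\varphi\circ c_v=c\rest Y_v$, such that $P_\gamma(c_v)=P_v$ for all $\gamma\in T_v$.

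Since $\calT$ is closed, $\Inst(P_v)\subseteq\calT$. By Lemma~\ref{lem:patterns}(4), the set $\{\alpha\in Y_v:\tp_{c_v}(\alpha)\in\calT\}$ contains a club of every $\gamma\in T_v$. Apply Theorem~\ref{thm:separate} again, to get a $k$-clopen subset $Y'_v$ of it which still contains such clubs. Let $c'$ agree with $c_v$ on $Y'_v$. Then (L1) holds on $Y'_v$, and $P_\gamma(c')=P_v$ for $\gamma\in T_v$.

\emph{Step 3: the remaining points.} The set
\[
 Y_*=(Y\cap X_k)\setminus\bigcup_vY'_v
\]
is $k$-clopen and contains $Y\cap X_k\cap Z_0$. It is nonstationary in every $\gamma\in E_k$. For $\gamma\in Y$ this holds by Step 2, and for $\gamma\notin Y$ it holds because $Y$ is $j$-clopen. Therefore $c\rest Y_*$, which is $j$-predictable by Lemma~\ref{lem:trace}, is in fact $k$-predictable.

Define $c'$ on $Y_*$ by applying $\mathrm{Lift}_k$ to $c\rest Y_*$ and the types in $\calT$ of levels less than $k$. Now (L1) holds on all of $Y$. Let $t\in\calT$ have level less than $k$, and let $\delta$ be as in (L2). By Lemma~\ref{lem:reserve}(3), $\tp_c$ takes the value $\varphi t$ on a subset of $Y\cap X_k\cap Z_0\subseteq Y_*$ which is stationary in $\delta$. So (L2) for $t$ follows from (L2) in $\mathrm{Lift}_k$. Finally, $c'$ is $j$-predictable, since it is so on each of the finitely many pieces $T_v$, $Y'_v$ and $Y_*$.
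\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
Extend $c$ arbitrarily to $X_j$, and take a $j$-envelope $\hat c$. Let $C\subseteq\omega_j$ be a club of limit ordinals on which $\tp_{\hat c}$ takes values in $P_{\omega_j}(c)$. The set $Y=\acc C$ is $j$-clopen. Apply Lemma~\ref{lem:step} with $\delta=\omega_j$.
\end{proof}

\begin{corollary}\label{cor:realize}
Every admissible pattern of level $j$, where $1\leq j\leq n$, is the pattern of a coloring of $\omega_j$.
\end{corollary}

\begin{proof}
By Definition~\ref{def:admissible}(2) and induction on $j$, all admissible patterns of level $j$ have the same image under the map to a one-element set of colors. Apply Theorem~\ref{thm:lift} to a constant coloring.
\end{proof}

\section{Decidability of the monadic theory}\label{sec:decide}

In this section we derive Theorem~\ref{thm:main}. From the preceding sections we use only Lemma~\ref{lem:patterns}, Theorem~\ref{thm:lift} and Corollary~\ref{cor:realize}. For $j=0$ all patterns are empty, and the corresponding statements are trivial.

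A \emph{word} is a function from a nonzero ordinal below $\omega_{n+1}$ to a finite alphabet. For a sequence of words $\langle w_i\rangle$, let $w[\alpha,\beta)$ be the concatenation of the $w_i$ with $\alpha\leq i<\beta$. A \emph{morphism} is a map $h$ from words to a finite set $H$ such that the value of $h$ on a concatenation depends only on the sequence of its values on the factors.

\begin{definition}\label{def:table}
Let $j\leq n$. A sequence $\langle w_i:i<\omega_j\rangle$ is \emph{$e$-normal} if $h(w_i)=e$ for all nonlimit $i$, and
\[
 h(w[\alpha,\beta))=h(w_\alpha)\qquad\text{whenever $\alpha<\beta<\omega_j$ and $\beta$ is a successor.}
\]
Its \emph{pattern} is the pattern at $\omega_j$ of the coloring $i\mapsto h(w_i)$.

A \emph{table} for $h$ consists of the values of $h$ on one-letter words, a binary operation on $H$, and functions $L_j$, $j\leq n$, which assign an element $L_j(e,P)\in H$ to each $e\in H$ and each pattern $P$ of level $j$ over $H$. We require that $h(uv)=h(u)\cdot h(v)$, and that $h(w[0,\omega_j))=L_j(e,P)$ for every $e$-normal sequence of length $\omega_j$ with pattern $P$.
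\end{definition}

A table is a finite object. Nothing is required of its entries at arguments which do not arise from words.

A \emph{grouping} of a limit ordinal $\rho$ is an increasing, continuous, cofinal map $\pi:\cf\rho\to\rho$ which sends nonlimit ordinals to nonlimit ordinals. For a sequence $\langle w_i:i<\rho\rangle$, its \emph{blocks} are the words $w[\pi(i),\pi(i+1))$.

\begin{lemma}\label{lem:grouping}
For every morphism $h$, every sequence of words of limit length $\rho<\omega_{n+1}$ has a grouping with $\pi(0)>0$ whose blocks form an $e$-normal sequence, for some $e$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:ramsey} to the successor ordinals below $\rho$. We get an unbounded set $J$ of successor ordinals and an element $e$ with $h(w[\alpha,\beta))=e$ for all $\alpha<\beta$ in $J$. Choose a grouping $\pi$ which sends nonlimit ordinals into $J$, such that there is always some $x_i\in J$ with $\pi(i)<x_i<\pi(i+1)$. For every successor $l>i$ we have $h(w[\pi(i),\pi(l)))=h(w[\pi(i),x_i))\cdot e$, and this does not depend on $l$.
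\end{proof}

Fix a table. Call a type $(k,a,R)$ over $H$ \emph{$e$-good} if $a\cdot e=a$ and $L_k(e,R)\cdot a=e$. Call a pattern $P$ over $H$ \emph{$e$-coherent} if $e\cdot e=e$ and all types in $\Inst(P)$ are $e$-good.

\begin{lemma}\label{lem:coherent}
\begin{enumerate}[(1)]
\item The pattern of an $e$-normal sequence is $e$-coherent.
\item Let $c$ be an $H$-coloring of a club of $\omega_j$ with $e$-coherent pattern $P$. There is a grouping $\pi$ of $\omega_j$, with $\pi(0)=1$, which has the following property. Every sequence $\langle v_i:i<\omega_j\rangle$ with $h(v_i)=e$ for nonlimit $i$ and $h(v_i)=c(\pi(i))$ for limit $i$ is $e$-normal and has pattern $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider any sequence $\langle w_i:i<\omega_j\rangle$ with $h(w_i)=e$ for nonlimit $i$. We claim that it is $e$-normal if and only if $e\cdot e=e$ and every limit $\gamma<\omega_j$ has an $e$-good type for the coloring $i\mapsto h(w_i)$.

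Let $\gamma$ have type $(k,a,R)$, and suppose that the equation in Definition~\ref{def:table} holds for all successors $\beta<\gamma$. Let $\alpha<\gamma$ be nonlimit. The blocks of a grouping of $\gamma$ which starts at $\alpha$ form an $e$-normal sequence, and its pattern is $R$ by Lemma~\ref{lem:patterns}(1). Hence
\begin{equation}\label{eq:limit}
 h(w[\alpha,\gamma+1))=L_k(e,R)\cdot a .
\end{equation}
If the sequence is $e$-normal, then evaluating $h$ on $w[0,2)$, $w[\gamma,\gamma+2)$ and $w[0,\gamma+1)$ gives the required equations. For the converse, use induction on the successor $\beta$. If $\beta-1$ is a successor greater than $\alpha$, use $h(w_\alpha)\cdot e=h(w_\alpha)$. If $\beta-1=\gamma>\alpha$ is a limit, then \eqref{eq:limit} gives $h(w[\alpha+1,\beta))=e$, and we use the same equation. This proves the claim.

Clause (1) now follows from Lemma~\ref{lem:patterns}(4). In (2), the same lemma gives a club on which $\tp_c$ is $e$-good. Choose $\pi$ sending limit ordinals into this club, and apply Lemma~\ref{lem:patterns}(1) and the claim.
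\end{proof}

The next proposition eliminates an existential set quantifier.

\begin{proposition}\label{prop:project}
Let $\Lambda'\to\Lambda$ be a surjection of alphabets, and let $h'$ be a morphism from $\Lambda'$-words to $H'$. For a $\Lambda$-word $w$ put
\[
 h(w)=\{h'(w'):w'\text{ projects to }w\}\in H=H'^+ .
\]
Then $h$ is a morphism, and from a table for $h'$ one can compute a table for $h$.
\end{proposition}

\begin{proof}
The factors of a concatenation can be lifted independently, so $h$ is a morphism. Its values on letters are computable, and the binary operation is the elementwise product.

Let $\Gamma=\{(A,a):a\in A\in H\}$, with projections $\varphi_1$ and $\varphi_2$. Define $L_j(S,P)$ to be the set of all products $m\cdot L'_j(e,\varphi_2P^*)$ such that
\begin{itemize}
\item $m,e\in S$;
\item $P^*$ is an admissible pattern of level $j$ over $\Gamma$, and $\varphi_1P^*=P$;
\item $\varphi_2P^*$ is $e$-coherent for the table of $h'$.
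\end{itemize}
If this set is empty, use an arbitrary value. Let $\langle w_i:i<\omega_j\rangle$ be $S$-normal for $h$, with coloring $c(i)=h(w_i)$ and pattern $P$. We show that $h(w[0,\omega_j))$ is the set just described.

Let $w'_i$ be lifts of the $w_i$. Take a grouping $\pi$ from Lemma~\ref{lem:grouping} whose blocks are $e$-normal for $h'$. Let $c'(i)$ be the $h'$-value of the $i$th block, and let $m=h'(w'[0,\pi(0)))$. By $S$-normality, $m,e\in S$ and $c'(i)\in c(\pi(i))$. Let $P^*$ be the pattern of $i\mapsto(c(\pi(i)),c'(i))$. By Lemmas~\ref{lem:patterns} and \ref{lem:coherent}(1), it satisfies the conditions above, and $h'(w'[0,\omega_j))=m\cdot L'_j(e,\varphi_2P^*)$.

Conversely, let $m$, $e$ and $P^*$ satisfy these conditions. By Theorem~\ref{thm:lift} there is a coloring $c'$ of a club, with $c'(i)\in c(i)$, whose pattern is $\varphi_2P^*$. Take $\pi$ from Lemma~\ref{lem:coherent}(2) for $c'$. The block $w[\pi(i),\pi(i+1))$ has $h$-value $c(\pi(i))$. So it has a lift with $h'$-value $e$ if $i$ is nonlimit, and a lift with $h'$-value $c'(\pi(i))$ if $i$ is a limit. Also $w_0$ has a lift with $h'$-value $m$. The concatenation of these lifts projects to $w[0,\omega_j)$ and has $h'$-value $m\cdot L'_j(e,\varphi_2P^*)$.
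\end{proof}

\begin{proposition}\label{prop:range}
The range of a morphism $h$ can be computed from a table for $h$.
\end{proposition}

\begin{proof}
Let $H_0$ be the least subset of $H$ which contains the values on letters, is closed under the binary operation, and contains $L_j(e,P)$ whenever $j\leq n$, $e\in H_0$, and $P$ is an admissible $e$-coherent pattern of level $j$ over $H_0$. This set is computable.

The range of $h$ has these closure properties, by Corollary~\ref{cor:realize} and Lemma~\ref{lem:coherent}(2). Conversely, we show that $h(w)\in H_0$ by induction on the length of $w$. The successor case is clear. If the length is a limit, apply Lemma~\ref{lem:grouping} to the letters of $w$. It expresses $w$ as a shorter word followed by an $e$-normal sequence of shorter words. The pattern of this sequence is admissible and $e$-coherent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
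We show that $V_0$ is as required. A nonzero ordinal below $\omega_{n+1}$ with $r$ distinguished subsets is a word over $\{0,1\}^r$. By recursion on a formula $\psi$ with $r$ free variables, we compute a table for a morphism $h_\psi$, together with a set of values whose preimage is the set of words satisfying $\psi$.

For atomic $\psi$, let $h_\psi(w)$ be the set of words of length one or two which occur as subsequences of $w$. Here we can take $L_j(e,P)=e$. For a negation, take the complementary set of values. For a conjunction, use the product of the two morphisms; its table is computable by Lemma~\ref{lem:patterns}(2). For an existential quantifier, use Proposition~\ref{prop:project}.

Given a sentence $\psi$, Proposition~\ref{prop:range} now decides whether it holds in every nonzero ordinal below $\omega_{n+1}$. Its truth in $0$ is checked directly.

Finally, having cofinality $\omega_k$ is monadically expressible, by induction on $k$. Indeed, a limit ordinal has cofinality at most $\omega_k$ exactly when it has a closed cofinal subset with no point of cofinality at least $\omega_k$. The ordinal $\omega_k$ is the least one of cofinality $\omega_k$, so it is characterized among ordinals by a sentence. Its theory is therefore decidable for $k\leq n$.
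\end{proof}

Since the operators $d_m$ are monadically definable, we obtain the following.

\begin{corollary}\label{cor:algebra}
In $V_0$, the first-order theory of the Boolean algebra $\Pow(\omega_n)$ with the operators $d_0$ and $d_1$ is decidable. In particular, the bimodal provability logic of $(\omega_n;\tau_0,\tau_1)$ with propositional quantifiers is decidable.
\end{corollary}

\section{On Shelah's splitting principle}\label{sec:splitting}

In this section we prove the consistency of the principle $(**)$ from the introduction to \cite{Sh75}. There the two equalities below are only required modulo the nonstationary ideal. Derived sets are taken in the space $\omega_2$.

\begin{theorem}\label{thm:split}
If ZFC is consistent, then so is ZFC together with CH and the following statement. Let $A\subseteq\omega_2$ be a stationary set of ordinals of cofinality $\omega$, and let $d_1(A)=B_0\cup B_1$. Then $A$ can be partitioned into stationary sets $A_0$ and $A_1$ with $d_1(A_0)=B_0$ and $d_1(A_1)=B_1$.
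\end{theorem}

\begin{proof}
Take $n=2$ and work in $V_1$, where CH holds. Let $\langle x_\eta:\eta<\omega_1\rangle$ list $\emptyset$, $\omega_1$ and the entries of an Ulam matrix on $\omega_1$. Every stationary subset of $\omega_1$ is split into two stationary sets by some $x_\eta$. Put
\[
 A(\eta)=\{\alpha\in A:\otp C^1_\alpha\in x_\eta\}.
\]
For $\delta\in E_1$, the map $\alpha\mapsto\otp C^1_\alpha$ is an order isomorphism from $\acc C^1_\delta$ onto a club of $\omega_1$. So there is $\eta(\delta)$ such that $A(\eta(\delta))$ is stationary in $\delta$ exactly if $\delta\in B_0$, and $A\setminus A(\eta(\delta))$ is stationary in $\delta$ exactly if $\delta\in B_1$.

By Theorem~\ref{thm:force}(1), after renaming values, there is $g:\omega_2\to\omega_1$ which has value $\eta(\delta)$ on a club of each $\delta\in E_1$. Let $A'=\{\alpha\in A:\alpha\in A(g(\alpha))\}$. Then $d_1(A')=B_0$ and $d_1(A\setminus A')=B_1$. Take $Z_0$ and $Z_1$ from Theorem~\ref{thm:force}(2) for $\mathcal A=\{A\}$. The sets $A_0=(A'\cup(A\cap Z_0))\setminus Z_1$ and $A_1=A\setminus A_0$ are as required.
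\end{proof}

\begin{remark}\label{rem:zfc}
The proof above uses that every coloring of the points of cofinality $\omega_1$ by $\omega_1$ colors can be uniformized on clubs. Below $\omega_4$ this cannot hold for all uncountable cofinalities at once, even with two colors. This is why patterns have to record covers.

Indeed, suppose that $2^{\omega_2}=\omega_3$. By Shelah's theorem \cite{Sh10}, $\diamondsuit$ holds on the ordinals of cofinality $\omega_1$ below $\omega_3$, and this yields a two-coloring of them which cannot be uniformized. Otherwise, choose distinct functions $y_\delta:\omega_2\to2$ for the ordinals $\delta<\omega_4$ of cofinality $\omega_3$. If every coloring $\delta\mapsto y_\delta(i)$ could be uniformized, then by intersecting $\omega_2$ clubs in each $\delta$ we would obtain pairwise disjoint clubs in these ordinals. This contradicts Fodor's lemma.
\end{remark}

\end{document}
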